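\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TN}{\mathbb{T}^{\mathbb{N}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\area}{\mathrm{area}}

\begin{document}

\title[Factors of random substitution tilings of the line]{Factors of random substitution tilings of the line:\\ the typical three-interval exchange is not prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random interval exchange transformation and a choice of tile lengths define a random substitution tiling of the line. Weak mixing says that such a system has no rotation factors, and one would like to know whether it has any factors at all. We show that almost every three-interval exchange is not prime. This answers a question of Chaika and Eskin and disproves a conjecture of Chaika and Kra. In fact the typical three-interval exchange has no nontrivial prime factor, embeds in a flow, and commutes with an infinite-dimensional torus. The same holds in every genus for all permutations whose two endpoints are different singularities, outside of two explicit families. For these permutations Veech's question on simplicity also has a negative answer. There are corresponding results for almost every deformation of the tiling, which apply whenever the associated surface has at least three singularities.
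\end{abstract}
\maketitle

\tableofcontents

\begin{center}
\begin{tabular}{|p{1in}|p{4.4in}|p{.55in}|}
\hline
\multicolumn{3}{|c|}{Index of Notation}\\
\hline
Symbol & Meaning & Section\\
\hline
$T$, $\pi$, $\lambda$ & Interval exchange, its permutation and its lengths & \S\ref{subsec:results}\\
$h$, $X_h$, $\varphi_t$ & Tile lengths, tiling space, translation flow & \S\ref{subsec:results}\\
$\Sigma$, $s_0$, $s_1$ & Singularities, and those at the two endpoints & \S\ref{subsec:results}\\
$I(u)$, $\tau(u)$ & Points with a return of address $u$, and their displacement & \S\ref{subsec:returns}\\
$b$, $\kappa$ & Class of the loops around $\Sigma'\subset\Sigma$, and the residue $\langle b,h\rangle$ & \S\ref{subsec:surfaces}\\
$\ell(R)$ & Distance from an automorphism $R$ to the identity & \S\ref{subsec:joinings}\\
$S(u)$ & Points of a surface on an L-shaped loop of class $u$ & \S\ref{sec:torus}\\
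\hline
\end{tabular}
\end{center}

\section{Introduction and statement of results}

A measure-preserving system is \textbf{prime} if its only factors are itself and the one-point system. Weak mixing excludes factors of one special kind, the rotations, while primeness excludes all of them. The standard approach to primeness goes through self-joinings. A system is \textbf{simple} if each of its ergodic self-joinings is either the product measure or the graph of an element of its \textbf{centralizer}, the group of automorphisms which commute with it. Veech \cite{V:prime}, who called this property S, showed that every nontrivial factor of a simple system is the quotient by a compact subgroup of the centralizer.

For systems with a random hierarchical structure, weak mixing is by now well understood. It holds for almost every interval exchange which is not a rotation \cite{KS,V:metric,AF}, and in higher genus there are polynomial rates for flows and for maps \cite{BS,Forni,AFS}. Trevi\~no \cite{Trevino} proved polynomial rates for random substitution tilings in any dimension. In his work the randomness has two sources: the sequence of substitutions, and a cohomology class which deforms the tiles.

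These theorems leave open whether a typical system has factors which are not rotations. The oldest case of this problem is that of interval exchanges and their suspensions, which are the model for the theory of random substitution tilings. In 1982 Veech asked whether typical interval exchanges are simple \cite[Question 4.9]{V:prime}. Three-interval exchanges which are simple and prime were found by del Junco \cite{dJ} and by Ferenczi, Holton and Zamboni \cite{FHZ}, for sets of parameters of measure zero. Chaika and Eskin \cite{CE} proved that almost every three-interval exchange is not simple. They asked whether it is prime, and noted that they did not see how to apply their method to typical exchanges with other permutations. Chaika and Kra \cite{CK} then built a prime system with many self-joinings, and conjectured that almost every three-interval exchange is prime \cite[Conjecture 1]{CK}.

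This paper shows that the conjecture is false, and that the same phenomenon occurs in every genus. The polynomial estimates mentioned above come from the expanding directions of the renormalization cocycle on return vectors. The factors found here come from a direction which the cocycle fixes.

Here is the idea. A fixed direction allows two supertiles $A,B$ of arbitrarily high level whose lengths differ by a constant $\kappa$. Suppose that the tiling looks, for the most part, like a repetition of the patch $A^{2N-k}B^k$, with $N$ much larger than $k$. Let $t$ be the length of $A^N$. The length of the patch is $2t+k\kappa$, so translation by $2t$ acts nearly like translation by $-k\kappa$. Translation by $t$ acts nearly like the identity on one half of the space, and like translation by $-k\kappa$ on the other half. It is thus an approximate square root of translation by $-k\kappa$, and it is only half as far from the identity. Square roots with this property can be corrected to exact ones by iteration. Two different square roots of the same map differ by an involution, and an involution gives a factor.

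\subsection{Statement of results}\label{subsec:results}
Let $\pi$ be an irreducible permutation of $M$ letters and $\lambda\in\R^M_+$. Let $T:I\to I$ be the corresponding exchange of intervals $I_1,\dots,I_M$. For $h\in\R_+^M$ let $\varphi_t$ be the special flow over $T$ on
$$X_h=\{(x,s): x\in I_i,\ 0\le s<h_i,\ 1\le i\le M\},$$
with normalized Lebesgue measure. This is the translation flow on a space of tilings of $\R$ with tile lengths $h_1,\dots,h_M$, and $h$ is the deformation parameter (see \S\ref{subsec:returns}).

The map $T$ can be suspended to a translation surface $S$ of some genus $g$, made from a polygon with $2M$ sides. The vertices of the polygon give a finite set $\Sigma\subset S$ of \textbf{singularities}. A singularity of cone angle $2\pi(m+1)$ has \textbf{order} $m\geq0$, and it is called a \textbf{zero} if $m>0$. The leftmost and rightmost vertices give singularities $s_0$ and $s_1$, which may coincide. All of these data depend only on $\pi$, as does the connected component of a stratum of abelian differentials in which $S$ lies.

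\begin{definition}\label{def:split}
A nonempty proper subset $\Sigma'\subset\Sigma$ is \textbf{detachable} if
\begin{enumerate}
\item the sum of the orders of its points is even, and
\item in case $g\ge2$ and $S$ lies in the hyperelliptic component $\mathcal H^{hyp}(g-1,g-1)$, the set $\Sigma'$ contains both zeros or neither.
\end{enumerate}
The permutation $\pi$ is \textbf{split} if some detachable set contains exactly one of $s_0,s_1$.
\end{definition}

Equivalently (Lemma \ref{lem:split}), $\pi$ is split exactly when $s_0\ne s_1$, with two exceptions: when $s_0,s_1$ are the only two zeros of odd order, and when they are the two zeros of a surface in $\mathcal H^{hyp}(g-1,g-1)$.

\begin{theorem}\label{thm:main}
Let $\pi$ be a split permutation. For almost every $\lambda$ the interval exchange $T$ has the following properties.
\begin{enumerate}
\item No nontrivial factor of $T$ is prime, and none is simple. In particular $T$ is neither prime nor simple.
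\item $T$ is the time-one map of a measure-preserving flow. More generally, if a locally compact second countable abelian group $A$ contains $\Z$ as a closed subgroup, then $T$ extends to a free measure-preserving action of $A$.
\item The centralizer of $T$ contains the infinite-dimensional torus $\TN$, is a union of one-parameter subgroups, and is extremely amenable.
\item Every self-joining of $T$ is a weak limit of powers of $T$. Hence the ergodic self-joinings are dense, that is, the self-joinings form a Poulsen simplex.
\end{enumerate}
\end{theorem}

Recall that a topological group is \textbf{extremely amenable} if each of its continuous actions on a compact space has a fixed point.

\begin{corollary}\label{cor:main}
Almost every three-interval exchange with permutation $(3,2,1)$ has properties (1)--(4). Moreover, for every irreducible $\pi$ and almost every $(\lambda,\beta)$ with $\beta\in I$, the first return map of $T$ to $[0,\beta)$ has properties (1) and (2).
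\end{corollary}

The next theorem is about deformations. A detachable set $\Sigma'$ determines a nonzero vector $b\in\Z^M$, the homology class of the loops around $\Sigma'$ (see \S\ref{subsec:surfaces}).

\begin{theorem}\label{thm:flows}
Suppose that $\pi$ has a detachable set, as is always the case if $|\Sigma|\ge3$. Then the following hold for almost every $\lambda$.
\begin{enumerate}
\item For every $h\in\R^M_+$ with $\langle b,h\rangle\neq0$, the centralizer of the tiling flow on $X_h$ contains $\TN$. In particular the flow is not prime.
\item For almost every $h$, the flow is weakly mixing, none of its nontrivial factors is prime or simple, and its closure in the automorphism group of $X_h$ is extremely amenable.
\end{enumerate}
\end{theorem}

\begin{remark}
A few comments on the scope of the theorems and on their sources.
\begin{enumerate}
\item In genus one, and in the principal stratum $\mathcal H(1,\dots,1)$ of any genus $g\geq 3$, being split just means that $s_0\neq s_1$. In genus at least two the maps of Theorem \ref{thm:main} are polynomially weakly mixing \cite{AFS}. So polynomial weak mixing is compatible with having no prime factor at all.
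\item Theorem \ref{thm:main} makes no claim when $s_0=s_1$, or for the two exceptional families. This leaves out the symmetric permutations on four or more letters. Theorem \ref{thm:flows} makes no claim about genuine translation flows, for which $\langle b,h\rangle=0$. The tilings here are one-dimensional, and their substitutions are not assumed to be uniformly expanding as they are in \cite{Trevino}.
\item ``Almost every'' cannot be replaced by ``every weakly mixing'', because of the examples in \cite{dJ,FHZ}.
\item For three intervals, property (4) and the non-simplicity of $T$ itself are the theorem of Chaika and Eskin \cite{CE}. Towers whose heights differ by one go back to Katok and Stepin \cite{KS}. They are central in \cite{CE}, as is renormalization on tori with two marked points. The new ingredient here is the simultaneous control of a power of $T$ and of its square. The related whirly property was proved for typical three-interval exchanges by Wu \cite{Wu}.
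\item Properties of this kind were known for the generic automorphism in the sense of Baire. It has roots \cite{King}, is not prime \cite{Ageev}, embeds in a flow \cite{RS}, and has a centralizer which contains $\TN$ \cite{SE} and is extremely amenable \cite{MT}. Those results suggested the list in Theorem \ref{thm:main}, but they say nothing about a given finite-dimensional family.
\item Chaika and Kra made a second conjecture, about induced maps of odometers. It is disproved in Appendix \ref{sec:odometers}.
\end{enumerate}
\end{remark}

The plan is the following. Background on tilings, surfaces and joinings is collected in \S\ref{sec:background}. In \S\ref{sec:halving} the square root property described above is defined and its consequences are derived; that section is pure ergodic theory. The required pattern of return vectors is found on a torus with two marked points in \S\ref{sec:torus}, carried to higher genus by a surgery in \S\ref{sec:surgery}, and shown to occur at infinitely many scales in \S\ref{sec:renorm}. The theorems are proved in \S\ref{sec:proofs}.

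\section{Background: tilings, surfaces and joinings}\label{sec:background}

\subsection{Tilings and return vectors}\label{subsec:returns}
A point $(x,s)\in X_h$ determines a tiling of $\R$. Its $n$th tile has label $i$ and length $h_i$ if $T^nx\in I_i$, and its $0$th tile starts at $-s$. For almost every $\lambda$ this identifies $\varphi_t$ with the translation action on a tiling space. Rauzy--Veech induction groups the tiles into supertiles by a sequence of substitutions from a finite list, and a random $\lambda$ makes this sequence random. For almost every $\lambda$ the map $T$ is ergodic \cite{Masur,V:gauss}, and then so is $\varphi_t$ for every $h$. Ergodicity is assumed from now on.

Suppose that $T$ translates $I_i$ by $\tau_i$, and set $\tau(u)=\sum_iu_i\tau_i$ for $u\in\R^M$. For $u\in\Z^M$ let $I(u)$ be the set of $x\in I$ for which there is an $n\geq1$ such that
\begin{itemize}
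\item exactly $u_i$ of the points $x,Tx,\dots,T^{n-1}x$ lie in $I_i$, for each $i$, and
\item $T^nx$ lies in the same interval of the partition as $x$.
\end{itemize}
In the language of \cite{Trevino}, $\langle u,h\rangle$ is then a return vector, and $u$ plays the role of its address. For every $h$,
\begin{equation}\label{eqn:return}
\varphi_{\langle u,h\rangle}(x,s)=(x+\tau(u),s)\qquad\text{whenever }(x,s)\in X_h\text{ and }x\in I(u).
\end{equation}

\subsection{Surfaces and residues}\label{subsec:surfaces}
The following construction is standard; see \cite{V:gauss,Yoccoz}. Take $y\in\R^M$ with $\sum_{i\le j}y_i>0>\sum_{\pi(i)\le j}y_i$ for $1\le j<M$. Form an upper broken line from the vectors $(\lambda_i,y_i)$ in their natural order, and a lower one from the same vectors in the order given by $\pi$. Gluing corresponding sides gives the surface $S=S(\pi,\lambda,y)$, and $(\lambda,y)$ are local period coordinates. The first return map of the vertical flow to the horizontal segment $I$ is $T$. Up to a null set, $S$ is the union of open rectangles with bases $I_1,\dots,I_M$.

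Let $e_i$ be the loop which goes up through the $i$th rectangle and returns along $I$. These loops form a basis of $H_1(S\setminus\Sigma;\Z)$, dual under the intersection pairing to the sides of the polygon. This identifies
$$H_1(S\setminus\Sigma;\Z)=\Z^M,$$
and a deformation parameter $h$ becomes a class in $H^1(S\setminus\Sigma;\R)$. The horizontal holonomy of a class $u$ is $-\tau(u)$.

For a nonempty proper subset $\Sigma'\subset\Sigma$, let $b\in\Z^M$ be the sum of small positive loops around the points of $\Sigma'$. The number $\kappa=\langle b,h\rangle$ is the \textbf{residue} of $h$. The class $b$ has zero holonomy, so $\tau(b)=0$. It is not the zero class, since it has intersection number $\pm1$ with any path from $\Sigma'$ to $\Sigma\setminus\Sigma'$. The upper broken line is a path from $s_0$ to $s_1$, and so
\begin{equation}\label{eqn:residue}
\langle b,(1,\dots,1)\rangle=\pm1\qquad\text{if $\Sigma'$ contains exactly one of }s_0,s_1.
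\end{equation}

Four facts about strata will be used.
\begin{enumerate}
\item[(S1)] (Kontsevich--Zorich \cite{KZ}.) Let $g\ge2$. Hyperelliptic components occur only in $\mathcal H(2g-2)$ and $\mathcal H(g-1,g-1)$. Each surface in $\mathcal H^{hyp}(g-1,g-1)$ has an isometry which exchanges its two zeros. A stratum has at most one non-hyperelliptic component, unless $g\ge4$ and all orders are even. In that case it has two, distinguished by the \textbf{parity}
$$\sum_{i=1}^g(\mathrm{ind}\,\alpha_i+1)(\mathrm{ind}\,\beta_i+1)\pmod 2.$$
Here $\alpha_i,\beta_i$ is a symplectic basis of smooth simple closed curves and $\mathrm{ind}$ is the turning number. If $g\geq3$ and all orders are even, then the stratum contains surfaces of both parities.
\item[(S2)] Giving names to the zeros does not disconnect a component \cite{Boissy}. Neither does adding named points of order zero, since the configuration spaces of a connected surface are connected.
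\item[(S3)] On the unit area surfaces of a component, with named singularities, the flow $g_r=\mathrm{diag}(e^r,e^{-r})$ is ergodic for a finite invariant measure in the Lebesgue class \cite{Masur,V:gauss,V:teich}.
\item[(S4)] Every component with $g\geq2$ contains the suspensions of some permutation of $M'$ letters which exchanges $1$ and $M'$ \cite{Rauzy,V:gauss}.
\end{enumerate}

\begin{lemma}\label{lem:split}
A detachable set exists if $|\Sigma|\ge3$. The permutation $\pi$ is split if and only if $s_0\ne s_1$ and $\{s_0,s_1\}$ is neither the set of all zeros of odd order nor the pair of zeros of a surface in $\mathcal H^{hyp}(g-1,g-1)$, $g\geq2$.
\end{lemma}
\begin{proof}
Let $|\Sigma|\geq3$. A single point of order zero is detachable. If there is no such point, then there are at least three zeros and condition (2) of Definition \ref{def:split} is void. One can then take one zero of even order or two of odd order.

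The conditions in the second statement are clearly necessary. Assume them. If $S\in\mathcal H^{hyp}(g-1,g-1)$ with $g\ge2$, then one of $s_0,s_1$ has order zero, and that point is detachable. Otherwise take whichever of $s_0,s_1$ has even order. If both have odd order, take $s_0$ together with a third zero of odd order.
\end{proof}

\subsection{Automorphisms and joinings}\label{subsec:joinings}
Let $(X,\mu)$ be a standard probability space. An automorphism $R$ is identified with the unitary operator $f\mapsto f\circ R$. The weak and strong operator topologies agree on the group $\mathrm{Aut}(X,\mu)$ and make it a Polish group. A measure $\rho$ on $X\times X$ with both marginals equal to $\mu$ is identified with the Markov operator $J$ defined by $\int f(p)f'(q)\,d\rho=\int f\cdot Jf'\,d\mu$. Markov operators form a convex set which is compact and metrizable in the weak topology. The \textbf{self-joinings} of an action are those $\rho$ which are invariant under the diagonal action.

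Fix a sequence of sets $A_i$ which is dense in the measure algebra, and put
$$\ell(J)=\sum_{i\ge1}2^{-i}\big(\mu(A_i)-\langle J\mathbf 1_{A_i},\mathbf 1_{A_i}\rangle\big).$$
The function $\ell$ is affine and weakly continuous. For an automorphism it equals $\frac12\sum_i2^{-i}\mu(A_i\triangle R^{-1}A_i)$, so $\ell(R^{-1})=\ell(R)$ and $\ell(RR')\le\ell(R)+\ell(R')$. On a closed abelian subgroup of $\mathrm{Aut}(X,\mu)$, the function $\ell(R^{-1}R')$ is a complete invariant metric which induces the topology.

\section{Halving}\label{sec:halving}
In this section $G$ is a closed abelian subgroup of $\mathrm{Aut}(X,\mu)$.

\begin{definition}
An element $R\in G$ can be \textbf{halved in $G$} if there are $R_j\in G$ such that
$$R_j^2\to R\qquad\text{and}\qquad R_j\to\tfrac12(\Id+R)\ \text{ weakly}.$$
\end{definition}

For such a sequence $\ell(R_j)\to\frac12\ell(R)$. The $R_j$ may be chosen in any dense subgroup of $G$. The set of elements which can be halved contains $\Id$. It is symmetric, by taking adjoints, and closed, by a diagonal argument. In applications the property will be checked through the next lemma.

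\begin{lemma}\label{lem:criterion}
Suppose that $X$ is a bounded Borel subset of a Euclidean space and that $G$ acts ergodically. Let $R,Q_j\in G$ be such that
$$\min\{|Q_jp-p|,\,|RQ_jp-p|\}\to0\qquad\text{and}\qquad|RQ_j^2p-p|\to0$$
in measure. Then $R$ can be halved in $G$.
\end{lemma}
\begin{proof}
Assume $R\neq\Id$. The second hypothesis says that $RQ_j^2\to\Id$. Pass to a subsequence along which $Q_j$ converges weakly to some $J$, and let $\rho$ be the measure of $J$. Put $\Phi(p,q)=\min\{|q-p|,|Rq-p|\}$. By Lusin's theorem, $\Phi$ agrees with a continuous function with the same bound outside a set $X\times E$, where $\mu(E)$ is arbitrarily small. All the measures involved have marginals $\mu$, so
$$\int\Phi\,d\rho=\lim_j\int\Phi(p,Q_jp)\,d\mu=0.$$
Thus $\rho$ is carried by the graphs of $\Id$ and $R^{-1}$. The mass which the fiber of $\rho$ over $p$ gives to the point $p$ is a $G$-invariant function of $p$, hence a constant $a$. So $J=a\,\Id+(1-a)R^{-1}$. Passing to the limit in $Q_j=R^{-1}Q_j^{-1}(RQ_j^2)$ gives
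$$J=R^{-1}J^*=aR^{-1}+(1-a)\Id,$$
and so $a=\frac12$. The sequence $R_j=Q_j^{-1}$ halves $R$.
\end{proof}

\subsection{Roots, flows and tori}

\begin{lemma}\label{lem:roots}
Let $0<\delta\le\infty$, and suppose that every $R\in G$ with $\ell(R)<\delta$ can be halved in $G$. Then for each such $R$:
\begin{enumerate}
\item there are $Q_j\in G$ with $Q_j^2=R$ and $Q_j\to\frac12(\Id+R)$ weakly;
\item there is a continuous homomorphism $t\mapsto R^t$ from $\R$ to $G$ with $R^1=R$ and $\ell(R^t)\le2|t|\ell(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
First, every $E\in G$ with $\ell(E)<\delta$ has a square root $D\in G$ with $\ell(D)\le2\ell(E)$. To see this, put $E_0=E$. Given $E_n$, halving provides $D_n\in G$ such that $\ell(D_n)\le\ell(E_n)$ and such that $E_{n+1}=E_nD_n^{-2}$ satisfies $\ell(E_{n+1})\le\frac12\ell(E_n)$. (If $E_n=\Id$, take $D_n=\Id$.) By completeness the product $D=\prod_{n\geq0}D_n$ converges, and $\ell(D)\le2\ell(E)$. Since $E=E_{n+1}(D_0\cdots D_n)^2$ for all $n$, we get $D^2=E$.

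Now let $R_j$ halve $R$. For large $j$ let $D^{(j)}$ be the square root of $RR_j^{-2}$ just constructed. Then $D^{(j)}\to\Id$ strongly, and $Q_j=R_jD^{(j)}$ satisfies (1).

For (2), use (1) repeatedly to find $P_0=R,P_1,P_2,\dots$ in $G$ with $P_{n+1}^2=P_n$ and $\ell(P_{n+1})\le\frac12(1+4^{-n-1})\ell(P_n)$. Then $\ell(P_n)\le2^{1-n}\ell(R)$. The formula $R^{m/2^n}=P_n^m$ defines a homomorphism on the dyadic rationals which satisfies $\ell(R^t)\le2|t|\ell(R)$. It extends to $\R$ by completeness.
\end{proof}

\begin{proposition}\label{prop:torus}
Suppose that $G$ is not discrete and that all elements in some neighborhood of $\Id$ can be halved in $G$. Then $G$ has a compact subgroup isomorphic to $\TN$.
\end{proposition}
\begin{proof}
Let $\delta$ be as in Lemma \ref{lem:roots}, and take $R\in G$ with $0<\ell(R)<\delta/2$. Apply Lemma \ref{lem:roots}(1) to $R^2$ to get square roots $Q_j$, and put $V_j=Q_jR^{-1}$. Then
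$$V_j^2=\Id\qquad\text{and}\qquad V_j\to\tfrac12(R^{-1}+R)\ \text{ weakly}.$$
Hence $\ell(V_j)\to\ell(R)$. So $G$ contains an involution $V\neq\Id$ with $\ell(V)\le2\ell(R)$. The one-parameter group $V^t$ of Lemma \ref{lem:roots}(2) is a nontrivial homomorphism $\R/2\Z\to G$. Its image lies within distance $4\ell(R)$ of $\Id$.

As $\ell(R)$ can be arbitrarily small, there are nontrivial continuous homomorphisms $c_n:\mathbb T\to G$ with images within $2^{-n}$ of $\Id$. The map $(z_n)\mapsto\prod_nc_n(z_n)$ is a continuous homomorphism from $\TN$ onto a compact subgroup $K\subset G$. The dual of $K$ is a subgroup of a countable free abelian group, so it is free, and $K$ is a torus of finite or countable dimension. A finite-dimensional torus does not have arbitrarily small nontrivial subgroups. Hence $K\cong\TN$.
\end{proof}

Suppose that $\mu$ has no atoms and that an involution $V\neq\Id$ commutes with an action. Then the $V$-invariant sets form a factor which is proper and nontrivial. So an action which commutes with $\TN$ is not prime.

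\subsection{Factors, joinings and fixed points}

\begin{proposition}\label{prop:abstract}
Let $G$ be the closure of an ergodic action of $\Z$ or $\R$ on a space which is not a single atom. Suppose that every element of the action can be halved in $G$. Then:
\begin{enumerate}
\item the action is weakly mixing;
\item $G$ is a union of one-parameter subgroups and contains $\TN$;
\item the weak closure $W$ of $G$ among Markov operators is convex;
\item no nontrivial factor of the action is prime or simple;
\item $G$ is extremely amenable.
\end{enumerate}
\end{proposition}
The proof of non-simplicity below is a Baire category variant of the construction in \cite{CE}. The proof of (5) is modeled on Glasner's argument for groups of measurable maps \cite{Glasner}.
\begin{proof}
Since the set of elements which can be halved is closed, it is all of $G$.

(1) An eigenfunction of the action is an eigenfunction of each $R\in G$, with some eigenvalue $\chi(R)$. If $R_j$ halves $R$, then $\frac12(1+\chi(R))=\lim\chi(R_j)$ has modulus one. So $\chi(R)=1$, and the eigenfunction is constant. In particular $\mu$ has no atoms.

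(2) The group $G$ is nontrivial, and repeated halving shows that it is not discrete. Apply Lemma \ref{lem:roots} with $\delta=\infty$, and Proposition \ref{prop:torus}.

(3) For $R,R'\in G$, the set $W$ contains $R\cdot\frac12(\Id+R^{-1}R')=\frac12(R+R')$. By taking limits, $W$ contains the midpoint of any two of its points. As it is closed, it is convex.

(4) Halving sequences can be taken in the action itself, and the two limits in the definition persist on any invariant subspace of $L^2$. So the hypothesis passes to nontrivial factors, and it is enough to treat the action itself. It is not prime, by (2).

To see that it is not simple, we show that the ergodic joinings are dense in $W$ for the \emph{strong} operator topology. Enumerate the functions $\mathbf 1_{A_m}\otimes\mathbf 1_{A_n}$ as $F_1,F_2,\dots$. Let $\mathcal A_N$ denote the ergodic average of length $N$ for the diagonal action. For a self-joining $\rho$ put
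$$\mathcal V(\rho)=\sum_i2^{-i}\Big(\lim_{N\to\infty}\int(\mathcal A_NF_i)^2\,d\rho-\rho(F_i)^2\Big).$$
By the mean ergodic theorem $\mathcal V\ge0$, with equality exactly when $\rho$ is ergodic. Each limit is also an infimum over $N$, so $\mathcal V$ is weakly upper semicontinuous. If $\rho=\sum_la_l\rho_l$ is a finite convex combination of ergodic joinings, then
\begin{equation}\label{eqn:variance}
\mathcal V(\rho)=\sum_i2^{-i}\sum_la_l\big(\rho_l(F_i)-\rho(F_i)\big)^2.
\end{equation}

Given $J\in W$, choose $R_l\in G$ converging weakly to $J$. Each $R_l$ is an ergodic joining. A convex set of operators has the same weak and strong closures, so there are finite convex combinations $J_n$ of $\{R_l:l\ge n\}$ which converge strongly to $J$. They belong to $W$ by (3), and $\mathcal V(J_n)\to0$ by (\ref{eqn:variance}). So for each $\varepsilon>0$ the set $\{\mathcal V<\varepsilon\}$ is strongly open and strongly dense in $W$. The strong topology on $W$ is completely metrizable, and Baire's theorem gives the claimed density.

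Now let $R$ be the time-one map of the action, and let $f\ne0$ have zero mean. By weak mixing $Rf\neq\pm f$, so $0<\|\frac12(f+Rf)\|_2<\|f\|_2$. Hence there is an ergodic self-joining $J$ with $0<\|Jf\|_2<\|f\|_2$. It is neither the product nor the graph of an automorphism.

(5) Let $G_n=\{R\in G:R^{2^n}=\Id\}$, a closed subgroup. Take $R\in G_1$, and let $Q_j$ be square roots of $R$ which converge weakly to the orthogonal projection $P=\frac12(\Id+R)$. Then $Q_iQ_j^{-1}\in G_1$, and $\lim_i\lim_jQ_iQ_j^{-1}=PP^*=P$ weakly. Also $RP=P$ and $\ell(P)=\frac12\ell(R)$. So, for suitable $i$ and $j$,
$$R=(Q_iQ_j^{-1})\cdot(RQ_iQ_j^{-1})$$
writes $R$ as a product of two elements of $G_1$, each with $\ell\le\frac35\ell(R)$.

Splitting each generator of a finite subgroup of $G_1$ in this way multiplies the sum of the squares of their lengths by at most $\frac{18}{25}$. So every finite subgroup of $G_1$ lies in a finite subgroup generated by elements $V_1,\dots,V_m\in G_1$ with $\sum\ell(V_i)^2$ arbitrarily small. The Haar measure of the latter group is the law of $\prod V_i^{\epsilon_i}$, where the $\epsilon_i$ are independent fair bits. For this measure a $1$-Lipschitz function has variance at most $\sum\ell(V_i)^2$. Since $G_1$ is separable, it therefore has an increasing sequence of finite subgroups with dense union whose Haar measures concentrate. That is, $G_1$ is a L\'evy group, and L\'evy groups are extremely amenable \cite{GM}.

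By Lemma \ref{lem:roots}, squaring maps $G_{n+1}$ onto $G_n$, with kernel $G_1$. It is open, being a continuous surjective homomorphism of Polish groups. Extreme amenability passes to extensions and to closures of increasing unions. So it remains to check that $\bigcup_nG_n$ is dense in $G$.

By (2), also in the case of $\Z$, the group $G$ is the closure of a one-parameter subgroup $\psi_t$. We have $\liminf_{L\to\infty}\ell(\psi_L)=0$. Otherwise $t\mapsto\psi_t$ would be a bijection from $\R$ onto $G$, while $G$ contains involutions. Take $L$ large with $\ell(\psi_L)$ small, and let $E^s$ be the one-parameter group through $E=\psi_{-L}$ given by Lemma \ref{lem:roots}. The homomorphism $s\mapsto\psi_{Ls}E^s$ has period one, so its image lies in the closure of $\bigcup_n G_n$. For $|t|\le L$ this image contains $\psi_tE^{t/L}$, which is within $2\ell(\psi_L)$ of $\psi_t$. Thus $\bigcup_nG_n$ is dense.
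\end{proof}

\section{Return vectors on a torus with two marked points}\label{sec:torus}
Let $S$ be a translation surface with singular set $\Sigma$. Let $u\in H_1(S\setminus\Sigma;\Z)$ have holonomy $(-\tau,t)$, with $\tau,t>0$. From a point $p$ draw the upward vertical segment of length $t$ and the rightward horizontal segment of length $\tau$. Define $S(u)$ to be the set of $p$ for which both segments avoid $\Sigma$ and have the same endpoint, and for which the loop ``vertical minus horizontal'' has class $u$. This is an open set.

\begin{lemma}\label{lem:model}
Let $k\ge1$ and $\varepsilon>0$. There are a flat torus $E$ of area one, two distinct points $P,Q\in E$, and a class $u\in H_1(E\setminus\{P,Q\};\Z)$ with $\tau=\frac12$ and $t>0$, such that
$$\area\big(E(u)\cup E(u+kb_P)\big)>1-\varepsilon\qquad\text{and}\qquad\area\big(E(2u+kb_P)\big)=1.$$
Here $b_P$ is the class of a small positive loop around $P$.
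\end{lemma}
\begin{proof}
Take an integer $N>\max\{k,k/\varepsilon\}$, and let $E$ be the quotient of $\R^2$ by the lattice generated by $(1,0)$ and $(-\frac1{2N},1)$. Let $P=(0,0)$ and $Q=(0,k)$, and let $\sigma$ be the vertical segment of length $k$ from $P$ to $Q$. The horizontal leaves of $E$ are circles of length one. Each of them, except the one through $P$, meets $\sigma$ in exactly $k$ points, and these lie in an arc of length less than $\frac k{2N}$.

The kernel of $H_1(E\setminus\{P,Q\};\Z)\to H_1(E;\Z)$ is generated by $b_P$, whose intersection number with $\sigma$ is $\pm1$. So a class is determined by its holonomy and its intersection number with $\sigma$. Count a leftward crossing of $\sigma$ as $+1$. The vector $(-\frac12,N)$ is in the lattice. Let $u_0$ and $u_1$ be the classes with this holonomy and with intersection numbers $0$ and $k$. Then $\{u_0,u_1\}=\{u,u+kb_P\}$ for some $u$.

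For almost every $p$ the vertical leaf through $p$ misses $\sigma$, so only the horizontal side of an L-shaped loop at $p$ can cross $\sigma$. Outside a set of points $p$ of area at most $k/N$, the horizontal segment of length $\frac12$ from $p$ contains all of the $k$ points of $\sigma$ on its leaf or none of them. So $p\in E(u_0)\cup E(u_1)$. For almost every $p$ the horizontal segment of length $1$ contains each of these points once. So $p\in E(u_0+u_1)$.
\end{proof}

\section{Surgery}\label{sec:surgery}
Fix $\pi$ and a detachable set $\Sigma'$. Let $\mathcal C$ be the connected component, in the space of unit area translation surfaces with named singularities $\Sigma$, which contains the normalized surfaces $S(\pi,\lambda,y)$. The next lemma uses a slit construction of the kind familiar from \cite{KZ,EMZ}.

\begin{lemma}\label{lem:surgery}
Let $E$ be a flat torus of area one, and let $D,D'\subset E$ be small disjoint discs. There is a surface in $\mathcal C$ which is obtained by changing $E$ only inside $D$ and $D'$. It has $\Sigma'$ in the part which replaces $D$, and $\Sigma\setminus\Sigma'$ in the part which replaces $D'$.
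\end{lemma}
\begin{proof}
Let $\mathcal C_1$ be any component of a stratum of genus at least two. Take a permutation as in (S4) and suspend it with first side $(1,1)$, last side $(1,-1)$, and all other sides equal to $(r,0)$, where $r$ is small. The polygon is a centrally symmetric hexagon with two short horizontal sides. So the surface is a flat torus which has been slit along a short horizontal segment, the two lips being reglued by an interval exchange.

Call this operation a $\mathcal C_1$-slit. After scaling, it can be performed in any small flat disc. It leaves the area unchanged and creates zeros with the orders of $\mathcal C_1$. On any torus it produces a surface of $\mathcal C_1$, because the torus and the size of the slit can be varied continuously.

By (S2), the names of the singularities can be assigned freely among points of equal order, and the points of order zero can be placed anywhere in the appropriate discs. So it suffices to create zeros of the correct orders in each disc, and to land in the correct component $\mathcal C_0$ of the stratum without names. If $g=1$ there is nothing to do. If all the zeros belong to one of the sets $\Sigma'$ and $\Sigma\setminus\Sigma'$, make a $\mathcal C_0$-slit in the corresponding disc.

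Suppose that both sets contain zeros. By condition (1) of Definition \ref{def:split}, their orders add up to $2g_1$ and $2g_2$, where $g_1,g_2\geq1$ and $g=g_1+g_2+1$. By condition (2), $\mathcal C_0$ is not hyperelliptic. The two lists of orders define strata of genus $g_1+1$ and $g_2+1$. Choose components $\mathcal C_1,\mathcal C_2$ of these strata. Make a $\mathcal C_1$-slit in $D$ and a $\mathcal C_2$-slit in $D'$, the first much shorter than the second.

The resulting surface lies in the correct stratum. It does not lie in a hyperelliptic component. Indeed, it has at least two zeros, and if it has exactly two then the shortest saddle connections issuing from them have different lengths. By (S1) it lies in $\mathcal C_0$, except possibly when $g\ge4$ and all orders are even.

In that last case, compute the parity with a symplectic basis made of two closed geodesics of the torus and of curves in the two modified discs. The torus contributes $1$. If $\mathcal C_i$ has parity $\phi_i$, the same computation with a single slit shows that the $i$th disc contributes $\phi_i-1$. The total is $\phi_1+\phi_2-1$. Since $g\ge4$, one of the genera $g_i+1$ is at least three, and by (S1) the corresponding $\phi_i$ can be chosen at will. So the parity of $\mathcal C_0$ can be matched.
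\end{proof}

\section{Renormalization}\label{sec:renorm}
Keep the notation of \S\ref{sec:surgery}, and let $b$ be the class of the loops around $\Sigma'$. Because the singularities are named, $b$ is well defined on every surface of $\mathcal C$ and is preserved by the flow $g_r$. It is the fixed direction mentioned in the introduction.

\begin{proposition}\label{prop:returns}
For almost every $\lambda$ and every $k\ge1$ there are $u_j\in\Z^M$ such that $0<\tau(u_j)\to0$ and
$$|I(u_j)\cup I(u_j+kb)|\to|I|,\qquad\qquad|I(2u_j+kb)|\to|I|.$$
\end{proposition}
\begin{proof}
Fix $k$ and $\varepsilon>0$. Let $\mathcal U\subset\mathcal C$ be the set of surfaces $S$ which carry a class $u$ with holonomy $(-\tau,t)$, where $0<\tau<1$ and $t>0$, such that
\begin{equation}\label{eqn:U}
\area\big(S(u)\cup S(u+kb)\big)>1-\varepsilon\qquad\text{and}\qquad\area\big(S(2u+kb)\big)>1-\varepsilon.
\end{equation}

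\emph{The set $\mathcal U$ is open.} Identify nearby surfaces with $S$ by piecewise affine homeomorphisms which preserve $\Sigma$ and have derivative close to the identity. Let $v$ be one of the three classes in (\ref{eqn:U}), and let $K\subset S(v)$ be compact. The loops based at points of $K$ stay a definite distance from $\Sigma$. On a nearby surface, draw from $p\in K$ the two segments determined by the new holonomy of $v$. They stay close to the old segments, so their endpoints lie in one small flat disc. Joining the endpoints in this disc gives a loop of class $v$. The joining segment then has zero holonomy, so the endpoints coincide. Thus $K$ remains in $S(v)$ for all nearby surfaces, and (\ref{eqn:U}) persists.

\emph{The set $\mathcal U$ is not empty.} Take $E,P,Q,u$ from Lemma \ref{lem:model}. Choose compact subsets of $E(u)\cup E(u+kb_P)$ and of $E(2u+kb_P)$, each of area greater than $1-\varepsilon$. Take discs $D\ni P$ and $D'\ni Q$ so small that they miss all the loops based at points of these compact sets. Let $S$ be the surface given by Lemma \ref{lem:surgery}. The inclusion of $E\setminus(D\cup D')$ in $S\setminus\Sigma$ preserves these loops. In homology it sends $b_P=[\partial D]$ to $b$. So $S\in\mathcal U$.

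By (S3), for almost every $S\in\mathcal C$ there are arbitrarily large $r$ with $g_rS\in\mathcal U$. The map $g_r$ preserves area, horizontal segments and vertical segments. So $S$ itself carries a class which satisfies (\ref{eqn:U}) with $0<\tau<e^{-r}$. For almost every $S$ this holds for all $k$ and all rational $\varepsilon$ at once. By Fubini's theorem, for almost every $\lambda$ there is a $y$ such that $S=S(\pi,\lambda,y)$ is such a surface. For each $k$ we obtain classes $u_j$ on $S$ which satisfy (\ref{eqn:U}) with $\varepsilon=1/j$ and $0<\tau(u_j)<1/j$.

It remains to pass from $S$ to $I$. Let $v$ be one of $u_j$, $u_j+kb$, $2u_j+kb$. Suppose that $p\in S(v)$ lies in the $i$th rectangle above a point $x$, and that $x+\tau(v)$ is interior to $I_i$. Then the horizontal side of the loop at $p$ lies in that rectangle. Sliding this side down to $I$ gives a loop of class $v$ which follows the vertical orbit of $x$ up to $T^nx=x+\tau(v)$, for some $n\geq1$, and returns along $I$. The coordinates of the class of this loop count the visits of $x,\dots,T^{n-1}x$ to the intervals $I_1,\dots,I_M$. So $x\in I(v)$.

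The condition on $x+\tau(v)$ excludes a set of length at most $2M/j$. The heights of the rectangles do not depend on $j$, so the proposition follows from (\ref{eqn:U}).
\end{proof}

\begin{corollary}\label{cor:halving}
Let $\lambda$ be as in Proposition \ref{prop:returns}. Let $h\in\R_+^M$ and $\kappa=\langle b,h\rangle$. Then for every $k\in\Z$ the map $\varphi_{k\kappa}$ can be halved in the closure of $\{\varphi_t\}$. If $\Sigma'$ contains exactly one of $s_0,s_1$, then every power of $T$ can be halved in the closure of $\{T^n\}$.
\end{corollary}
\begin{proof}
By symmetry it is enough to take $k\geq1$. Put $R=\varphi_{k\kappa}$ and $Q_j=\varphi_{\langle u_j,h\rangle}$. By (\ref{eqn:return}), the maps $Q_j$, $RQ_j$ and $RQ_j^2$ move the points of $X_h$ lying over $I(u_j)$, $I(u_j+kb)$ and $I(2u_j+kb)$, respectively, by at most $2\tau(u_j)$. So Lemma \ref{lem:criterion} applies.

For $T$, take $h=(1,\dots,1)$ and argue in the same way on $I$, with $R=T^{k\kappa}$ and $Q_j=T^{\langle u_j,h\rangle}$. By (\ref{eqn:residue}) we have $\kappa=\pm1$, so all powers of $T$ are obtained.
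\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be the closure of the powers of $T$. By Corollary \ref{cor:halving}, Proposition \ref{prop:abstract} applies for almost every $\lambda$. This gives (1).

Almost every interval exchange is rigid rank one by intervals \cite[Theorem 1.4]{V:metric}. For such a map every self-joining is a weak limit of convex combinations of powers; this result is due to King and is proved in \cite[\S2]{CE}. Since the weak closure of the powers is convex, (4) follows. In particular, every element of the centralizer is a limit of powers. So the centralizer is $G$, and (3) follows from Proposition \ref{prop:abstract}.

For (2), let $T^t$ be a one-parameter subgroup of $G$ with $T^1=T$, and let $K\subset G$ be a copy of $\TN$. The homomorphism $(t,V)\mapsto T^tV$ from $\R\times K$ to $G$ is injective. Indeed, if $T^t\in K$ for some $t\ne0$, then $T$ lies in a compact group and has discrete spectrum, which contradicts weak mixing.

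Now let $A\supset\Z$ be as in the statement. Continuous real characters extend from closed subgroups of locally compact abelian groups \cite[\S24]{HR}, so the inclusion $\Z\to\R$ extends to $A$. Countably many characters separate the points of $A/\Z$. Together these give a continuous injective homomorphism $A\to\R\times\TN$ which sends $1$ to $(1,0)$. Hence there is a continuous injective homomorphism $A\to G$ which sends $1$ to $T$. It is realized by a measurable action \cite{Mackey}. This action is ergodic and $A$ is abelian, so the stabilizer of a point is almost everywhere constant. By injectivity it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $\pi=(3,2,1)$ the polygon is a hexagon with opposite sides glued. The surface is a torus, and opposite vertices give the two different singularities, both of order zero. So $\pi$ is split.

For the second statement, suppose that $\beta\in I_i$, and cut $I_i$ in two at $\beta$. This presents $T$ as an exchange of $M+1$ intervals with an irreducible permutation. Its lengths are obtained from $(\lambda,\beta)$ by a linear change of coordinates. The letters $i$ and $i+1$ are adjacent on both broken lines, so the vertex between them is a singularity of order zero. This point is a detachable set, with $b=\pm(e_i-e_{i+1})$.

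Let $T_\beta$ be the first return map to $[0,\beta)$, which is ergodic. Let $h\in\Z^{M+1}$ have its first $i$ entries equal to $1$ and the others equal to $0$. Then $\langle b,h\rangle=\pm1$, and
$$T_\beta^{\langle u,h\rangle}x=x+\tau(u)\qquad\text{for }x\in I(u)\cap[0,\beta).$$
As in Corollary \ref{cor:halving}, Proposition \ref{prop:returns} and Lemma \ref{lem:criterion} show that every power of $T_\beta$ can be halved in the closure of the powers. Properties (1) and (2) were derived above from this fact alone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flows}]
Fix $\lambda$ as in Proposition \ref{prop:returns}. Let $u_j$ be the sequence for $k=1$, and put $v_j=2u_j+b$. By (\ref{eqn:return}),
\begin{equation}\label{eqn:rigid}
\varphi_{\langle v_j,h\rangle}\to\Id\qquad\text{for every }h.
\end{equation}
Let $\bar v_j$ be the orthogonal projection of $v_j$ to $b^\perp$. These projections lie in a lattice, and $\tau(\bar v_j)=\tau(v_j)$ is nonzero and tends to zero. Hence $\bar v_j\to\infty$. For large $j$ the entries of $v_j$ are non-negative, so also $\langle v_j,h\rangle\to\infty$.

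Now fix $h$ with $\kappa=\langle b,h\rangle\ne0$. Let $G$ be the closure of the flow, and let $G_\kappa$ be the closure of $\{\varphi_{k\kappa}:k\in\Z\}$. By Corollary \ref{cor:halving}, every element of $G_\kappa$ can be halved in $G$. The set
$$Z=\{t\in\R:\varphi_t\in G_\kappa\}$$
is a closed subgroup of $\R$ which contains $\kappa$. If $Z=\R$, then Proposition \ref{prop:abstract} applies and gives all the conclusions of (1) and (2) for this $h$.

Otherwise $Z=a\Z$, with $a=|\kappa|/m$ for some integer $m\geq1$. We will use the following observation: if $\varphi_{t_j}$ converges to an element of $G_\kappa$, then $t_j\to0$ modulo $a$. Indeed, any limit point $\theta$ of $t_j$ modulo $a$ satisfies $\varphi_\theta\in G_\kappa$.

By (\ref{eqn:rigid}) and the observation, $\langle v_j,h\rangle\to0$ modulo $a$. That is,
\begin{equation}\label{eqn:bad}
\exp\big(2\pi\imath\, m\langle v_j,h\rangle/\kappa\big)\to1.
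\end{equation}
On a hyperplane $\{h:\langle b,h\rangle=\kappa\}$ these are exponentials whose frequencies $m\bar v_j/\kappa$ tend to infinity. By the Riemann--Lebesgue lemma, (\ref{eqn:bad}) holds only on a null subset of the hyperplane, for each $m$. So $Z=\R$ for almost every $h$, which proves (2).

It remains to prove (1) when $Z=a\Z$. We check the hypotheses of Proposition \ref{prop:torus} for $G_\kappa$. Replace $\langle v_j,h\rangle$ by the nearest point of $a\Z$. Since $\varphi_t\neq\Id$ for $t\neq0$, this gives nontrivial elements of $G_\kappa$ which tend to $\Id$. So $G_\kappa$ is not discrete.

Let $\delta>0$ be the distance from $\varphi_{a/2}$ to $G_\kappa$, and take $R\in G_\kappa$ with $\ell(R)<\delta$. Let $\varphi_{t_j}$ halve $R$. By the observation, $2t_j\to0$ modulo $a$, so the only possible limit points of $t_j$ modulo $a$ are $0$ and $a/2$. The second is excluded because $\ell(\varphi_{t_j})\to\frac12\ell(R)<\delta$. So $t_j$ may be replaced by the nearest point of $a\Z$, and $R$ can be halved in $G_\kappa$. By Proposition \ref{prop:torus}, the group $G_\kappa$ contains $\TN$.
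\end{proof}

\appendix
\section{Induced maps of odometers}\label{sec:odometers}
Given integers $a_i\geq2$, write $x\in[0,1]$ as $\sum_ix_i/(a_1\cdots a_i)$, with digits $0\le x_i<a_i$. The odometer $O$ adds $1$ to the first digit and carries to the right. Chaika and Kra conjectured that for every sequence $(a_i)$ and almost every $\beta$, the first return map $O_\beta$ of $O$ to $[0,\beta]$ is prime \cite[Conjecture 2]{CK}.

\begin{proposition}
Let $a_i=2i$. For almost every $\beta$, the map $O_\beta$ satisfies the hypothesis of Proposition \ref{prop:abstract}. In particular it is not prime.
\end{proposition}
\begin{proof}
The map $O_\beta$ is ergodic. Fix $k\geq1$ and a rational $\varepsilon\in(0,1)$. For large even $i$ the events
$$\{\beta_i=k,\ \beta_{i+1}<\varepsilon a_{i+1}\}$$
are independent and have probability at least $\varepsilon/(2i)$. So almost every $\beta$ belongs to infinitely many of them. Take such an $i$, and put $q=a_1\cdots a_{i-1}$, $n=iq$ and $c=i\lfloor q\beta\rfloor$.

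Discard the points $x$ with $x_{i+1}\le\varepsilon a_{i+1}$ or $x_{i+1}=a_{i+1}-1$. For any other point, the digit in position $i+1$ stays above $\beta_{i+1}$ during the first $2n$ steps. During these steps the orbit therefore visits $[0,\beta]$ in two ways:
\begin{itemize}
\item its first $i-1$ digits are lexicographically smaller than those of $\beta$, or
\item its first $i-1$ digits equal those of $\beta$, and its $i$th digit is less than $k$.
\end{itemize}
The first condition is $q$-periodic in time and holds $\lfloor q\beta\rfloor$ times per period. The second is $2n$-periodic and holds $k$ times per period, all within a window of length $kq$.

So, outside a set of measure $O(\varepsilon+k/i)$, the number of visits in $n$ steps is $c$ or $c+k$, and the number in $2n$ steps is $2c+k$. Both $O^nx$ and $O^{2n}x$ are within $1/q$ of $x$, and so they lie in $[0,\beta]$ if $x\le\beta-1/q$. Letting $i\to\infty$ and $\varepsilon\to0$, Lemma \ref{lem:criterion} applies with $R=O_\beta^k$ and with the maps $O_\beta^c$ as the sequence $Q_j$. Negative powers follow by symmetry.
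\end{proof}

\end{document}
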